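\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{sublemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{anitem}[subsubsection]{}
\newtheorem{blank}[subsection]{}
\numberwithin{equation}{subsection}

\newcommand{\ol}{\overline}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Qlb}{\overline{\mathbb Q}_{\ell}}
\newcommand{\Gh}{\widehat{\Gamma}}
\newcommand{\Rig}{\mathscr R}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Spec}{\mathrm{Spec}}
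\newcommand{\Fr}{\mathrm{Frob}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\spe}{\mathrm{sp}}

\begin{document}

\title{Rigid representations and groups of Hodge type\\
in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Simpson showed that the real monodromy group of a rigid local system on a
complex projective manifold is of Hodge type. We establish this restriction
for \'etale fundamental groups in characteristic $p$. In particular, for
$n\ge3$, the profinite completion of $SL_n(\Z)$ or of $SL_n(\Z[1/p])$ is not
the fundamental group of a smooth projective variety over any algebraically
closed field of characteristic $p$.
\end{abstract}

\section{Introduction}

Let $X$ be a smooth connected projective variety over an algebraically closed
field $k$. When $k=\C$, Simpson \cite[Section 4]{Sim} proved that a semisimple
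representation of the topological fundamental group, if it is rigid inside its
Zariski closure, underlies a complex variation of Hodge structure. Its real
Zariski closure is therefore of \textit{Hodge type}: for a semisimple group,
this means an inner form of a compact group. It follows, for example, that
$SL_n(\Z)$ is not such a fundamental group if $n\ge3$. The quasi-projective
case is due to Mochizuki \cite{Moc}. Both proofs rest on harmonic metrics. One
may ask whether the restriction survives when $\mathrm{char}\,k=p>0$, where $X$
need not lift to characteristic zero: if the \'etale fundamental group
$\pi_1(X)$ is the profinite completion of a finitely generated group $\Gamma$,
must the rigid representations of $\Gamma$ be of Hodge type?

Several other properties of complex fundamental groups have counterparts in
characteristic $p$. Pridham \cite{Pri} obtained quadratic presentations of
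relative Malcev completions, Arapura \cite{Ara} found restrictions on the
prime-to-$p$ quotient, and Esnault, Shusterman and Srinivas \cite{ESS} proved
finite presentation. Closest to our question are the integrality theorems of
Esnault--Groechenig \cite{EG}, Klevdal--Patrikis \cite{KP} and
de~Jong--Esnault \cite{dJE}, which use $\ell$-adic companions to control
representations at the \textit{finite} places. None of these properties rules
out $SL_3(\Z[1/p])$: this group is finitely presented, and its representations
in characteristic zero are semisimple and integral away from $p$. As far as we
know, the question was open even in this case.

We answer it in Theorem \ref{T1}, which also treats tame fundamental groups of
open varieties over $\ol{\F}_p$, and their Frobenius-stable quotients. For
projective varieties the statement is the following.

\begin{thm}\label{T-main}
Let $X$ be a smooth connected projective variety over an algebraically closed
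field $k$ of characteristic $p>0$, and let $\Gamma$ be a finitely generated
group with $\Gh\simeq\pi_1(X)$. Let $G$ be a connected complex semisimple
group of adjoint type, and let $\rho:\Gamma\to G(\C)$ have Zariski dense image.
Assume that $\rho$ is cohomologically rigid; if $k=\ol{\F}_p$, it is enough that
$\rho$ be rigid. Then the real Zariski closure of $\rho(\Gamma)$ is a real form
of $G$, of Hodge type.

In particular, for $n\ge3$ and $m\ge1$, no open subgroup of
$\prod_{\ell\nmid m}SL_n(\Z_\ell)$ is the fundamental group of such a variety.
\end{thm}

The archimedean place is reached through the primes $\ell$ whose Frobenius
element is complex conjugation. By purity, conjugating the Frobenius traces of
a local system amounts to dualizing it; this is classical, and appears in
Drinfeld's work \cite{Dri2} as a property of a Galois action on a Dynkin diagram.
We transfer it from Frobenius elements to the elements of $\Gamma$. For this, the
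Frobenius traces have to be confined to one number field \textit{before} $\ell$ is
chosen. We deduce this from a bound on the period under Frobenius, so that over
$\ol{\F}_p$ we never need to know whether companions of rigid local systems are
rigid.

\begin{blank}\label{notation}
The following terminology is used throughout.

\begin{anitem}
Let $\F$ be an algebraic closure of $\F_p$, and $\Qb$ the field of algebraic
numbers in $\C$. Coefficient fields $\Qlb$ always have $\ell\ne p$. Scalar
extension along an embedding $\iota:\Qb\to\Qlb$ is again written $\iota$.
Representations have finite dimension. For profinite groups, representations
and cohomology are continuous, and we identify $\ell$-adic representations of a
fundamental group with lisse $\Qlb$-sheaves.
\end{anitem}

\begin{anitem}\label{tame}
Let $Y$ be a smooth connected variety over $\F$. A cover or a lisse sheaf is
\textit{tame} if its pullback to every smooth curve is tamely ramified at
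infinity \cite{KS}. The corresponding quotient of $\pi_1(Y)$ is $\pi_1^t(Y)$;
it equals $\pi_1(Y)$ if $Y$ is proper. Given a model $Y_0$ over $\F_q$,
conjugation by a lift of Frobenius to $\pi_1(Y_0)$ defines an automorphism
$\varphi$ of $\pi_1^t(Y)$, unique up to inner automorphisms. Passing to
$\F_{q^n}$ replaces $\varphi$ by $\varphi^n$. A quotient of $\pi_1^t(Y)$ is
\textit{Frobenius-stable} if, for some model, $\varphi$ maps its kernel onto
itself.
\end{anitem}

\begin{anitem}\label{bounded}
The letter $\Gamma$ denotes a finitely generated group, and $\Gh$ its profinite
completion. Restriction identifies the $\ell$-adic representations of $\Gh$
with the \textit{bounded} $\Qlb$-representations of $\Gamma$. For such a
representation $V$ one has $H^1(\Gh,V)=H^1(\Gamma,V)$, since a cocycle on
$\Gamma$ takes its values in any stable lattice containing its values on the
generators. If $V$ is a $\Qb$-representation of $\Gamma$, then $\iota V$ is
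bounded for all but finitely many $\ell$ and all $\iota$.
\end{anitem}

\begin{anitem}\label{rigid}
Let $G$ be a linear algebraic group over an algebraically closed field of
characteristic zero, with Lie algebra $\mathfrak g$. A point $\rho$ of the
affine scheme $\Hom(\Gamma,G)$ is \textit{rigid} if its orbit under conjugation
is Zariski open; the scheme may be non-reduced along this orbit. It is
\textit{cohomologically rigid} if $H^1(\Gamma,\Ad\circ\rho)=0$, and this
implies that it is rigid \cite{Weil2}.

There are finitely many open orbits, as each contains the generic point of an
irreducible component. If $G$ is defined over $\Qb$, every open orbit has a
$\Qb$-point, so the set of open orbits does not change under extension of the
algebraically closed field of coefficients.
\end{anitem}
\end{blank}

\section{Uniformly periodic representations}

Here we isolate an arithmetic condition on a representation of $\Gamma$, show
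that it makes the complex conjugate isomorphic to the dual, and verify it for
rigid representations.

\begin{defn}\label{D1}
A $\Qb$-representation $V$ of $\Gamma$ is \textit{uniformly periodic} if there
exist a smooth geometrically connected variety $Y_0$ over some $\F_q$, a
quotient $\Pi$ of $\pi_1^t(Y)$, where $Y=Y_0\otimes\F$, and a homomorphism
$u:\Gamma\to\Pi$, with the following property. For all but finitely many
$\ell$ and every $\iota:\Qb\to\Qlb$, there is an $\ell$-adic representation
$V_\iota$ of $\Pi$ such that

(i) $u^*V_\iota\simeq\iota V$, and

(ii) $\varphi^*V_\iota\simeq V_\iota$ as representations of $\pi_1^t(Y)$.
\end{defn}

\begin{remark}\label{R1}
The uniformity lies in the field $\F_q$, which is not allowed to depend on
$\ell$. No compatibility between the Frobenius traces of the various $V_\iota$
is required.
\end{remark}

We collect what we need about lisse sheaves over finite fields. The results are
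due to L.~Lafforgue, Deligne, Drinfeld and Chin.

\begin{thm}\label{companions}
Let $Y_0$ be a smooth geometrically connected variety over $\F_q$, and let
$V_0$ be an irreducible lisse $\Qlb$-sheaf on $Y_0$ with determinant of finite
order. Fix $\iota:\Qb\to\Qlb$.

\emph{(i)} There are a number field $E\subset\Qb$ and, for the closed points
$x$ of $Y_0$, polynomials $P_x\in E[t]$ with
$\iota P_x=\det(1-\Fr_x\,t,V_0)$. All complex roots of $P_x$ have absolute
value $1$.

\emph{(ii)} For every $\ell'\ne p$ and $\iota':\Qb\to\ol{\Q}_{\ell'}$, there is
an irreducible lisse $\ol{\Q}_{\ell'}$-sheaf $V_0'$ with determinant of finite
order, called the \emph{companion} of $V_0$, whose local polynomials are the
$\iota'P_x$. If $V_0$ is tame, so is $V_0'$.

\emph{(iii)} The identity components of the geometric monodromy groups of $V_0$
and $V_0'$, with their tautological representations, are obtained by scalar
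extension from one semisimple group over $\Qb$ and one representation of it.

\emph{(iv)} For given $\ell$ and $r$, there are finitely many tame irreducible
lisse $\Qlb$-sheaves of rank $r$ on $Y_0$, up to twists by rank one Weil
sheaves on $\Spec\,\F_q$.
\end{thm}

For (i), see \cite[Th\'eor\`eme VII.6]{Laf} and
\cite[Th\'eor\`emes 1.6 and 3.1]{Del3}. Companions are constructed in
\cite{Laf} for curves and in \cite[Theorem 1.1]{Dri1} in general; tameness is
tested on curves, where it follows from \cite[Th\'eor\`eme 9.8]{Del1}. Part
(iii) is \cite[Theorem 1.6]{Chin} for curves, and follows from
\cite[Theorem 1.4.1]{Dri2} in any dimension. Part (iv) is the tame case of
Deligne's finiteness theorem \cite{EK}.

\begin{sublemma}\label{L-betti}
Let $Z_0$ be smooth and projective over a finite field, and let $U_0$ and
$U_0'$ be lisse sheaves on $Z_0$, pure of weight $0$, whose local polynomials
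correspond under $\iota$ and $\iota'$. Then their cohomology groups on
$Z=Z_0\otimes\F$ have the same dimensions: $h^i(Z,U)=h^i(Z,U')$ for all $i$.
\end{sublemma}

\begin{proof}
The two $L$-functions correspond. By \cite[Corollaire 3.3.6]{Del2}, the group
$H^i$ is pure of weight $i$. Hence nothing cancels in the cohomological
expression for the $L$-function, and $h^i$ is the number of its reciprocal
zeros or poles of weight $i$.
\end{proof}

The next proposition is where complex conjugation enters.

\begin{prop}\label{P1}
Let $V$ be an irreducible, uniformly periodic $\Qb$-representation of $\Gamma$.
Then
\[
\ol{\Tr(\gamma,V)}=\Tr(\gamma^{-1},V)\qquad\text{for all }\gamma\in\Gamma.
\]
\end{prop}

\begin{proof}
Let $r=\dim V$, and let $Y_0$, $\Pi$ and $u$ be as in Definition \ref{D1}. Fix
an auxiliary prime $\ell_0\ne p$ and an embedding
$\iota_0:\Qb\to\ol{\Q}_{\ell_0}$. By Theorem \ref{companions} (iv), there are
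tame irreducible lisse $\ol{\Q}_{\ell_0}$-sheaves $U_1,\dots,U_s$ on $Y_0$, of
rank $r$ and with determinant of finite order, such that every other such sheaf
is a twist of one of them. Comparing determinants, we see that the twist is by
a root of unity.

Choose a finite Galois extension $M\subset\Qb$ of $\Q$ containing the number
fields attached to $U_1,\dots,U_s$ by Theorem \ref{companions} (i), and
containing $\Tr(\gamma,V)$ for all $\gamma\in\Gamma$. This is possible because
$\Gamma$ is finitely generated. By the \v{C}ebotarev density theorem for
$M/\Q$, infinitely many primes $\ell$ are unramified in $M$ and have complex
conjugation as a Frobenius element. Take one to which Definition \ref{D1}
applies. Then there are $\iota:\Qb\to\Qlb$ and $\sigma\in\Gal(\Qlb/\Q_\ell)$
with
\begin{equation}\label{eq-sigma}
\sigma(\iota(a))=\iota(\ol a)\qquad\text{for all }a\in M.
\end{equation}

The representation $V_\iota$ is irreducible, since $u^*V_\iota$ is. An
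isomorphism $\varphi^*V_\iota\simeq V_\iota$ makes it into a Weil sheaf $V_0$
on $Y_0$. After a twist, $V_0$ has determinant of finite order and is an
\'etale sheaf \cite[1.3.6 and 1.3.14]{Del2}. Its companion for $\iota_0$ is
tame and irreducible, hence is the twist of some $U_j$ by a root of unity.
Twisting $V_0$ by the inverse root of unity, we may assume that the companion
is $U_j$ itself. These twists do not change the restriction of $V_0$ to $Y$.

Now for each closed point $x$ we have $\Tr(\Fr_x,V_0)=\iota(t_x)$ with
$t_x\in M$. The number $t_x$ is the sum of the reciprocal roots of $P_x$. These
have absolute value $1$, so $\ol{t_x}$ is the sum of their inverses. By
(\ref{eq-sigma}), the identity
\[
\sigma\big(\Tr(g,V_0)\big)=\Tr(g^{-1},V_0)
\]
holds whenever $g\in\pi_1(Y_0)$ is a Frobenius element. Both sides are
continuous class functions, so by the \v{C}ebotarev density theorem for $Y_0$
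it holds for all $g$. Take for $g$ a lift of $u(\gamma)$ to $\pi_1(Y)$. We get
\[
\sigma\iota\big(\Tr(\gamma,V)\big)=\iota\big(\Tr(\gamma^{-1},V)\big),
\]
and since $\Tr(\gamma,V)\in M$, a second application of (\ref{eq-sigma})
finishes the proof.
\end{proof}

Frobenius acts on $\Gh$, but it has no reason to preserve $\Gamma$. We
therefore need to know that rigidity can be recognized on the profinite
completion.

\begin{lemma}\label{L-rigid}
Let $G$ be a linear algebraic group over $\Qlb$, let $\rho:\Gh\to G(\Qlb)$ be a
continuous homomorphism, and let $\varphi$ be a continuous automorphism of
$\Gh$. If $\rho|_\Gamma$ is rigid, then so is $(\rho\circ\varphi)|_\Gamma$.
\end{lemma}

\begin{proof}
A point of $\Hom(\Gamma,G)$ is rigid if and only if the local dimension of
$\Hom(\Gamma,G)$ at that point equals the dimension of its orbit. Indeed, every
irreducible component through the point is stable under the identity component
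$G^\circ$, and so contains its $G^\circ$-orbit. If the two dimensions agree,
every such component is the closure of this orbit, which is then a
neighbourhood of the point. The converse is clear.

The groups $\rho(\Gamma)$ and $\rho(\varphi(\Gamma))$ are both dense in
$\rho(\Gh)$, so they have the same centralizer, and the two orbits have the
same dimension. It remains to compare the local dimensions.

Choose a finite extension $L$ of $\Q_\ell$, a model of $G$ over $L$, and an
embedding $G\subset GL_n$ such that $\rho(\Gh)\subset GL_n(\mathcal O_L)$. The
completed local ring of $\Hom(\Gamma,G)$ at $\rho|_\Gamma$ pro-represents the
functor sending an artinian local $L$-algebra $A$, with residue field $L$, to
the set of liftings $\widetilde\rho:\Gamma\to G(A)$ of $\rho|_\Gamma$. Given
such a lifting, let $A_0\subset A$ be the $\mathcal O_L$-algebra generated by
the entries of $\widetilde\rho(\gamma)-\rho(\gamma)$, for $\gamma$ in a finite
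symmetric generating set. These entries are nilpotent, so $A_0$ is finite over
$\mathcal O_L$. Thus $\widetilde\rho(\Gamma)$ lies in the profinite group
$GL_n(A_0)\cap G(A)$, and $\widetilde\rho$ extends uniquely to a continuous
lifting of $\rho$ on $\Gh$.

The same applies to $\rho\circ\varphi$. Composition with $\varphi$ then
identifies the two functors, so the two completed local rings are isomorphic.
\end{proof}

\begin{prop}\label{P2}
Let $Y$ be a smooth connected variety over $\F$, and suppose that $\Gh$ is
isomorphic to a Frobenius-stable quotient of $\pi_1^t(Y)$. Let $G$ be a linear
algebraic group over $\Qb$, and let $\rho:\Gamma\to G(\Qb)$ be rigid. Then
$W\circ\rho$ is uniformly periodic for every algebraic representation $W$ of
$G$.
\end{prop}

\begin{proof}
Choose a model $Y_0$ over $\F_q$ for which $\varphi$ induces an automorphism of
the quotient $\Pi=\Gh$. Let $N$ be the number of open orbits in
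$\Hom(\Gamma,G)$. For any $\iota:\Qb\to\Qlb$, there are at most $N$ conjugacy
classes of continuous homomorphisms $\Gh\to(\iota G)(\Qlb)$ with rigid
restriction to $\Gamma$, by (\ref{rigid}). By Lemma \ref{L-rigid} they are
permuted by $\varphi$, hence fixed by $\varphi^{N!}$. For all but finitely many
$\ell$, the homomorphism $\iota\rho$ is bounded and defines one of these
classes. So Definition \ref{D1} is satisfied with the model
$Y_0\otimes\F_{q^{N!}}$.
\end{proof}

Over a larger base field we have to specialize to $\F$. The specialization map
on fundamental groups may have a kernel, and one closed point has to serve for
infinitely many $\ell$. We arrange this by the counting argument of
Esnault and Groechenig \cite{EG}, which was extended to general groups $G$ in
\cite{KP}.

\begin{prop}\label{P3}
Let $X$ be a smooth connected projective variety over an algebraically closed
field $k$ of characteristic $p$, and suppose that $\Gh\simeq\pi_1(X)$. Let $G$
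be a connected simple group of adjoint type over $\Qb$, and let
$\rho:\Gamma\to G(\Qb)$ be cohomologically rigid with Zariski dense image. Then
$W\circ\rho$ is uniformly periodic for every algebraic representation $W$ of
$G$.
\end{prop}

\begin{proof}
We give $G$ its split $\Q$-structure. For a discrete or profinite group
$\Delta$, let $\Rig_\ell(\Delta)$ be the set of isomorphism classes of
$\Qlb$-representations $V$ of $\Delta$ such that

$\bullet$ the Zariski closure of the image of $\Delta$, with its action on $V$,
is isomorphic to $G_{\Qlb}$ acting on its Lie algebra, and

$\bullet$ $H^1(\Delta,V)=0$.

\noindent
These representations are irreducible. The members of $\Rig_\ell(\Gamma)$ are
the $\Ad\circ\rho'$, for $\rho':\Gamma\to G(\Qlb)$ cohomologically rigid with
Zariski dense image. By (\ref{rigid}), they are defined over $\Qb$, and their
number $N$ is finite and independent of $\ell$. By (\ref{bounded}), we have
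$\Rig_\ell(\pi_1(X))\subset\Rig_\ell(\Gamma)$, with equality for all but
finitely many $\ell$. Fix $\ell_0\ne p$ for which equality holds.

We first specialize. There is a connected Galois \'etale cover $X'\to X$ such
that $\pi_1(X')$ acts through a pro-$\ell_0$ group on each member of
$\Rig_{\ell_0}(\pi_1(X))$. Spread it out to a Galois \'etale cover of smooth
projective schemes, with geometrically connected fibres, over a finitely
generated $\F_p$-subalgebra of $k$. Let $Y'\to Y$ be the fibre at an
$\F$-point. By \cite[X, 1.8, 2.4 and 3.9]{SGA1}, the specialization maps
\[
\spe:\pi_1(X)\to\pi_1(Y)\qquad\text{and}\qquad\pi_1(X')\to\pi_1(Y')
\]
are surjective, and induce isomorphisms on maximal prime-to-$p$ quotients. They
have the same kernel, because the two covers have the same Galois group.
Therefore every member of $\Rig_{\ell_0}(\pi_1(X))$ factors through $\spe$.

For any $\ell\ne p$, a lisse $\Qlb$-sheaf $V$ on $Y$ extends over the strict
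henselization of the base, and the smooth and proper base change theorems give
$H^1(Y,V)\simeq H^1(X,\spe^*V)$. In degree one, the cohomology of a lisse sheaf
is that of the fundamental group. We thus obtain injections
\begin{equation}\label{eq-sp}
\spe^*:\Rig_\ell(\pi_1(Y))\longrightarrow\Rig_\ell(\Gamma),
\end{equation}
and for $\ell=\ell_0$ this map is bijective. Choose a model $Y_0$ over $\F_q$.
Frobenius permutes the set on the left, which has at most $N$ elements.
Replacing $q$ by $q^{N!}$, we may assume that it acts trivially on this set for
every $\ell\ne p$.

We claim that (\ref{eq-sp}) is bijective for every $\ell\ne p$. Let
$V_1,\dots,V_N$ be the members of $\Rig_{\ell_0}(\pi_1(Y))$. As in the proof of
Proposition \ref{P1}, they descend to irreducible lisse sheaves on $Y_0$ with
determinant of finite order. Fix embeddings of $\Qb$ into $\ol{\Q}_{\ell_0}$
and $\Qlb$, and let $V_1',\dots,V_N'$ be the restrictions to $Y$ of their
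$\ell$-adic companions. Lemma \ref{L-betti} gives
\[
h^1(Y,V_i')=0,\qquad
h^0(Y,V_i'^{\vee}\otimes V_j')=h^0(Y,V_i^\vee\otimes V_j)=\delta_{ij}.
\]
In particular the $V_i'$ are pairwise non-isomorphic. Let $G_i$ be the Zariski
closure of the image of $\pi_1(Y)$ in $GL(V_i')$. By Theorem \ref{companions}
(iii), its identity component $G_i^\circ$ is $G_{\Qlb}$ in the adjoint
representation. So the claim will follow once we know that $G_i$ is connected.

Let $Z\to Y$ be the connected cover with group $G_i/G_i^\circ$; it is defined
over a finite extension of $\F_q$. The monodromy group of $V_i$ is connected,
hence unchanged by pullback to $Z$. Using Lemma \ref{L-betti} twice, we find,
for all $n\ge0$,
\[
h^0(Z,V_i'^{\otimes n})=h^0(Z,V_i^{\otimes n})
=h^0(Y,V_i^{\otimes n})=h^0(Y,V_i'^{\otimes n}).
\]
Thus $G_i$ and $G_i^\circ$ have the same invariants in every tensor power of
$V_i'$. On the other hand, $G_i$ is reductive and $V_i'$ is faithful with
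determinant of finite order, so every irreducible representation of
$G_i/G_i^\circ$ occurs in such a tensor power. It follows that $G_i=G_i^\circ$,
which proves the claim.

Now let $\ell\ne p$ and $\iota:\Qb\to\Qlb$ be arbitrary. By the claim,
$\Ad\circ\iota\rho$ comes from $\pi_1(Y)$. Since $\Ad$ is a closed immersion,
$\iota\rho=\rho_\iota\circ\spe|_\Gamma$ for a continuous homomorphism
$\rho_\iota:\pi_1(Y)\to G(\Qlb)$. By our choice of $q$, the representations
$\Ad\circ\rho_\iota\circ\varphi$ and $\Ad\circ\rho_\iota$ are isomorphic. An
isomorphism between them normalizes $\Ad(G)$, the Zariski closure of both
images. Hence $\rho_\iota\circ\varphi=\alpha\circ\rho_\iota$ for an
automorphism $\alpha$ of $G_{\Qlb}$. The outer automorphism group of $G$ embeds
in the symmetric group $S_3$, so $\alpha^6$ is inner, and
$\rho_\iota\circ\varphi^6$ is conjugate to $\rho_\iota$. Definition \ref{D1} is
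therefore satisfied with the model $Y_0\otimes\F_{q^6}$, with $\Pi=\pi_1(Y)$ and
$u=\spe|_\Gamma$.
\end{proof}

\section{The main result}

\begin{defn}\label{D2}
Following \cite[Section 4]{Sim}, a connected semisimple real algebraic group is
\textit{of Hodge type} if it is an inner form of its compact form, or
equivalently if it has a compact maximal torus. For a complex algebraic group
$G$, the \textit{real Zariski closure} of a subgroup of $G(\C)$ is its Zariski
closure in the Weil restriction $\mathrm{Res}_{\C/\R}\,G$.
\end{defn}

Up to isogeny, the simple real groups not of Hodge type are the complex groups,
$SL_n(\R)$ for $n\ge3$, $SL_n(\mathbb H)$ for $n\ge2$, $SO(a,b)$ for $a$ and
$b$ odd with $a+b\ge4$, and the groups $E_{6(6)}$ and $E_{6(-26)}$.

\begin{thm}\label{T1}
Let $\Gamma$ be a finitely generated group, $G$ a connected complex semisimple
group of adjoint type, and $\rho:\Gamma\to G(\C)$ a homomorphism with Zariski
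dense image. Assume one of the following.

\emph{(a)} The group $\Gh$ is a Frobenius-stable quotient of $\pi_1^t(Y)$, for
a smooth connected variety $Y$ over $\F$, and $\rho$ is rigid.

\emph{(b)} The group $\Gh$ is $\pi_1(X)$, for a smooth connected projective
variety $X$ over an algebraically closed field of characteristic $p$, and
$\rho$ is cohomologically rigid.

Then the real Zariski closure of $\rho(\Gamma)$ is a real form of $G$, of Hodge
type.
\end{thm}

\begin{proof}
It suffices to show that $\rho(\Gamma)$ is contained in the real points of a
real form $G_\R$ of Hodge type. Indeed, a real algebraic subgroup of $G_\R$
containing $\rho(\Gamma)$ has complexification $G$, by density, and so equals
$G_\R$. Since $G$ is the product of its simple factors, and the projections of
$\rho$ to these inherit the hypotheses, we may assume that $G$ is simple. By
(\ref{rigid}), we may also assume that $\rho$ takes values in $G(\Qb)$.

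Let $W$ be an irreducible representation of $G$. Then $W\circ\rho$ is
irreducible, and it is uniformly periodic, by Proposition \ref{P2} in case (a)
and by Proposition \ref{P3} in case (b). So Proposition \ref{P1} applies to it.

Let $\tau$ be the antiholomorphic involution of $G(\C)$ defining a compact real
form. In a basis of $W$ that is orthonormal for a Hermitian product invariant
under this compact group, the matrix of $\tau(g)$ is the conjugate transpose of
the matrix of $g^{-1}$. Hence, for all $\gamma\in\Gamma$ and all $W$,
\begin{equation}\label{eq-tau}
\Tr(\tau\rho(\gamma),W)=\ol{\Tr(\rho(\gamma)^{-1},W)}=\Tr(\rho(\gamma),W).
\end{equation}
The homomorphism $\tau\rho$ also has Zariski dense image. By (\ref{eq-tau}),
the irreducible representations $\Ad\circ\rho$ and $\Ad\circ\tau\rho$ are
isomorphic. An isomorphism between them normalizes $\Ad(G)$, so
$\tau\rho=\alpha\rho$ for an algebraic automorphism $\alpha$ of $G$. By
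(\ref{eq-tau}) and density, $\alpha$ preserves the character of every
irreducible representation. It therefore acts trivially on the Dynkin diagram,
that is, it is inner.

Put $\tau'=\alpha^{-1}\tau$. This antiholomorphic automorphism fixes
$\rho(\Gamma)$ pointwise. Its square is algebraic and fixes a Zariski dense
subset, so it is the identity. Thus $\tau'$ defines a real form $G_\R$ with
$\rho(\Gamma)\subset G_\R(\R)$. As $\tau'$ and $\tau$ differ by an inner
automorphism, $G_\R$ is of Hodge type.
\end{proof}

The first assertion of Theorem \ref{T-main} is a special case. We now apply the
theorem to lattices; part (iii) below contains the second assertion.

\begin{cor}\label{C1}
Let $\Pi$ be either the fundamental group of a smooth connected projective
variety over an algebraically closed field of characteristic $p$, or a
Frobenius-stable quotient of the tame fundamental group of a smooth connected
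variety over $\F$.

\emph{(i)} Let $H$ be a simply connected, absolutely almost simple group over a
number field $K$, and let $S$ be a finite set of places of $K$ containing the
archimedean ones, with $\sum_{v\in S}\mathrm{rank}_{K_v}H\ge2$. If $\Pi$ is the
profinite completion of an $S$-arithmetic subgroup of $H(K)$, then $K$ is
totally real, and $H$ is of Hodge type at every real place.

\emph{(ii)} Let $L$ be a connected simple real Lie group with trivial centre,
not of Hodge type. Then $\Pi$ is not the profinite completion of a cocompact
lattice in $L$. This applies to the fundamental group of any closed orientable
hyperbolic manifold of odd dimension at least $3$.

\emph{(iii)} For $n\ge3$ and $m\ge1$, the group $\Pi$ is not isomorphic to an
open subgroup of $\prod_{\ell\nmid m}SL_n(\Z_\ell)$.
\end{cor}

\begin{proof}
(i) An $S$-arithmetic subgroup $\Gamma$ is finitely generated. Under the
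hypothesis on the rank it is infinite, and $H^1(\Gamma,V)=0$ for every complex
representation $V$, by Margulis \cite[Chapters VIII and IX]{Mar}. Consider the
Zariski closure of $\Gamma$ in the almost $\Q$-simple group
$\mathrm{Res}_{K/\Q}H$. Its identity component is nontrivial, and it is normal
because the Zariski dense group $H(K)$ commensurates $\Gamma$. So $\Gamma$ is
Zariski dense in $\mathrm{Res}_{K/\Q}H$.

Let $K\to\C$ be an embedding, inducing the place $v$. The resulting
homomorphism $\rho:\Gamma\to H^{\mathrm{ad}}(\C)$ has Zariski dense image and
is cohomologically rigid. The real Zariski closure of its image is
$\mathrm{Res}_{K_v/\R}H^{\mathrm{ad}}_{K_v}$. By Theorem \ref{T1} this is a
real form of $H^{\mathrm{ad}}_\C$, of Hodge type. Comparing dimensions, we get
$K_v=\R$.

(ii) The group $L$ is noncompact and is not $PSL_2(\R)$, since it is not of
Hodge type. A cocompact lattice $\Gamma\subset L$ is finitely generated, is
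Zariski dense in $L$ by Borel's density theorem, and satisfies
$H^1(\Gamma,\mathrm{Lie}\,L)=0$ by Weil \cite{Weil1,Weil2}. Take $G=L$ if $L$
is a complex group, and take for $G$ the complexification of $L$ otherwise. If
$\Pi\simeq\Gh$, the inclusion $\Gamma\to G(\C)$ contradicts Theorem \ref{T1}.

(iii) By strong approximation and the congruence subgroup theorem \cite{BMS},
the product is the profinite completion of $SL_n(\Z[1/m])$. Its open subgroups
are the completions of the subgroups of finite index. Now apply (i) to $H=SL_n$
over $\Q$.
\end{proof}

\begin{remark}\label{R2}
(i) Lattices of Hodge type do occur in case (a). Let $Y$ be a connected
component of the moduli space, over $\F$, of principally polarized abelian
varieties of dimension $g\ge2$ with full level $m\ge3$ prime to $p$. The
prime-to-$p$ Tate module of the universal family is tame, by semistable
reduction. It defines a Frobenius-stable quotient of $\pi_1^t(Y)$, which by
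\cite[IV.5.10]{FC} is the principal congruence subgroup of level $m$ in
$\prod_{\ell\ne p}Sp_{2g}(\Z_\ell)$. By \cite{BMS}, this is the profinite
completion of a subgroup of finite index in $Sp_{2g}(\Z[1/p])$. Corollary
\ref{C1} (iii) says that no smooth variety over a finite field, not even a
curve, carries an analogous tame tower for $SL_n$ with $n\ge3$.

(ii) Case (a) includes $\pi_1(X)$ for any normal connected proper variety $X$
over $\F$, since this group is a Frobenius-stable quotient of the tame
fundamental group of the smooth locus.

(iii) Density and connectedness were not used in Proposition \ref{P2}. So if
$\Gh$ is as in case (a), every irreducible rigid $\rho:\Gamma\to SL_r(\C)$
satisfies $\ol\rho\simeq\rho^\vee$, whatever its Zariski closure. The same then
holds for all Galois conjugates of $\rho$, and hence the field generated by the
traces of $\rho$ is totally real or CM.

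(iv) Two features of the complex theory are not obtained here. When
$k\ne\ol{\F}_p$, we do not treat representations that are rigid without being
cohomologically rigid, because the count in Proposition \ref{P3} uses the
vanishing of $H^1$. Also, Simpson deforms an arbitrary representation to a
variation of Hodge structure, and in this way excludes $SL_n(\Z)$ even as a
split quotient of the fundamental group. Our method applies to a quotient when
it is Frobenius-stable, or when the representation stays rigid, in the sense
required by Theorem \ref{T1}, on the larger group.
\end{remark}

\end{document}
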